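# The sharp range of optimality of the triangular lattice in optimal location problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the approximation of a density by a discrete measure $\sum_i m_i\delta_{z_i}$ in the $p$-Wasserstein metric, under a constraint on the Rényi entropy of order $\alpha$ of the masses. Bouchitté, Jimenez and Mahadevan conjectured that the asymptotic error constant is the same for all $\alpha<1$. For $p=2$ in the plane, Bourne and Cristoferi proved this for $\alpha\le0.583$. We show that in this case the triangular lattice is asymptotically optimal if and only if $\alpha\le12/7$. This range contains all of the conjectured one, as well as the Shannon entropy. We also prove the planar conjecture for $1\le p\le4$. Finally, we show that the general conjecture is false: in every dimension $d\ge2$ and for every $\alpha>0$ it fails when $p$ is large.

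## 1. Introduction

Let $f$ be a probability density on a compact set $\Omega\subset\mathbb R^d$, and let $\mu=\sum_i m_i\delta_{z_i}$ be a probability measure with finitely many atoms $z_i\in\Omega$. For $p\ge1$, the error made in replacing $f$ by $\mu$ is
$$W_p^p(f,\mu)=\inf\Big\{\sum_i\int_{C_i}|x-z_i|^pf\,dx:\ (C_i)\text{ partitions }\Omega,\ \int_{C_i}f\,dx=m_i\Big\}.$$
We measure the complexity of $\mu$ by the exponential of its Rényi entropy,
$$N_\alpha(\mu)=\Big(\sum_i m_i^\alpha\Big)^{\frac1{1-\alpha}}\quad(\alpha\neq1),\qquad N_1(\mu)=\exp\Big(-\sum_i m_i\log m_i\Big).$$
With $Q$ the unit cube, set
$$C_{p,d}(\alpha)=\inf_\mu N_\alpha(\mu)^{p/d}\,W_p^p(\mathbf 1_Q,\mu).$$
Filling $Q$ with small copies of one configuration shows that $C_{p,d}(\alpha)$ is also the limit of $N^{p/d}\inf\{W_p^p(\mathbf 1_Q,\mu):N_\alpha(\mu)\le N\}$ as $N\to\infty$. It is therefore the constant in the asymptotic formulas of Bouchitté, Jimenez and Mahadevan [3]. For $\alpha=0$ and $\alpha=1$ it is Zador's constant for fixed-rate and variable-rate quantization, respectively [15].

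Let $P_6$ be a regular hexagon of unit area centred at the origin. Fejes Tóth's theorem on sums of moments [7, 11] gives
$$C_{p,2}(0)=c_6(p):=\int_{P_6}|x|^p\,dx,\qquad c_6:=c_6(2)=\frac5{18\sqrt3}.$$
It was conjectured in [3, Section 3.6(ii)] that $C_{p,d}(\alpha)$ does not depend on $\alpha\in(-\infty,1)$; see also [4, Section 1]. In the plane this says that the triangular lattice remains optimal when unequal masses are rewarded.

For $p=d=2$, the work of Bourne, Peletier and Theil [5] covers $\alpha\le1/2$. Bourne and Cristoferi [4] reached $\alpha\le0.583$, and treated the remaining $\alpha<1$ under an unproved hypothesis on minimizers. We know of no later improvement.

### 1.1. Main results

**Theorem 1.1 (Sharp range for the quadratic cost).** *We have*
$$C_{2,2}(\alpha)=c_6\quad\text{if }\alpha\le\tfrac{12}7,\qquad\qquad C_{2,2}(\alpha)<c_6\quad\text{if }\alpha>\tfrac{12}7.$$
*Moreover, let $\Omega$ be a convex polygon of unit area with at most six sides. Then $W_2^2(\mathbf 1_\Omega,\mu)\ge c_6/N_\alpha(\mu)$ for every $\mu$ and every $\alpha\le12/7$.*

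For $\alpha<1$, define the penalized and constrained errors
$$\mathrm{m_p}(\alpha,\delta)=\inf_\mu\Big\{W_2^2(f,\mu)+\delta\sum_i m_i^\alpha\Big\},\qquad \mathrm{m_c}(\alpha,L)=\inf\Big\{W_2^2(f,\mu):\sum_i m_i^\alpha\le L\Big\}.$$
The next result extends the two main asymptotic formulas of [4] to all $\alpha<1$. For $\alpha>0$ it also removes the assumptions that $f$ is lower semi-continuous and bounded away from zero.

**Theorem 1.2 (Arbitrary densities).** *Let $\alpha\in(0,1)$, let $f$ be any probability density on a compact set $\Omega\subset\mathbb R^2$, and put $I=\int_\Omega f^{1/(2-\alpha)}dx$. Then*
$$\lim_{\delta\to0}\Big(\frac{c_6}{\delta(1-\alpha)}\Big)^{\frac1{2-\alpha}}\mathrm{m_p}(\alpha,\delta)=\frac{2-\alpha}{1-\alpha}\,c_6I,\qquad \lim_{L\to\infty}L^{\frac1{1-\alpha}}\mathrm{m_c}(\alpha,L)=c_6I^{\frac{2-\alpha}{1-\alpha}}.$$

**Theorem 1.3 (Other exponents).** *If $1\le p\le4$ and $\alpha\le1$, then $C_{p,2}(\alpha)=c_6(p)$.*

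**Theorem 1.4 (Failure of the general conjecture).** *Let $d\ge2$ and $\alpha>0$. Then $C_{p,d}(\alpha)<C_{p,d}(0)$ for all sufficiently large $p$.*

Thus, in the plane, Zador's two constants agree for $1\le p\le4$ and differ for large $p$. We do not determine where the transition in $p$ occurs, nor the value of $C_{2,2}(\alpha)$ for $12/7<\alpha<2$.

### 1.2. Sketch of the proofs

The proofs in [4, 5] adapt Gruber's argument [11]. The energy of each cell is bounded below by an affine function of its area and its number of sides, and the sides are summed by Euler's formula. The bound is false for very small cells with fewer than six sides. The restriction $\alpha\le0.583$ comes from the need to exclude such cells.

We allow small cells but leave them out of Euler's formula. We pass to a dual inequality in which each particle carries a weight, and we build the Laguerre tessellation from the heavier particles only. The contribution of a light particle is estimated separately by the coarea formula. The threshold $12/7$ is the value beyond which it pays to break the corners of the hexagons into tiny cells.

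For $p\ne2$ the optimal cells are curved. We avoid them by slicing the dual inequality into level sets. Each level set is a union of discs and has its own polygonal Laguerre tessellation.

For large $p$ the problem approaches that of covering by equal balls. The overlaps can then be assigned unevenly at no cost, which lowers the entropy.

### 1.3. Literature on crystallization and quantization

The case $\alpha=1$ of Theorem 1.1 gives the value of the planar variable-rate constant predicted by Gersho [8]. We are not aware of an earlier proof. General lower bounds for variable-rate quantization are studied in [13], and Rényi entropy constraints on the line in [14]. In three dimensions even the case $\alpha=0$ is open; see [1] for recent local results.

Our dual weights play the role of the codeword lengths in the Lagrangian formulation of [10]. The combination of Laguerre cells, the moment lemma and Euler's formula comes from [5, 7, 11]. The passage from uniform to general densities is in the spirit of [2, 9]. The link between large $p$ and coverings is classical [9, Section 10].

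### 1.4. Organization of the paper

Section 2 collects preliminaries. Sections 3–6 prove Theorems 1.1–1.4, in that order. All decimal inequalities are evaluations of explicit elementary expressions.

## 2. Preliminaries

### 2.1. Notation

We write $a_+=\max\{a,0\}$. Let $\mathsf H$ be a regular hexagon centred at the origin with circumradius $1$. Its inradius is $h=\sqrt3/2$ and its area is $A=3\sqrt3/2$. The mean of $|x|^2$ over $\mathsf H$ is $c_6A=5/12$.

### 2.2. Facts from convex geometry

Given distinct points $z_i$ and weights $w_i$, the *Laguerre cell* of $z_i$ in a convex polygon $U$ is the set of points of $U$ at which $w_i-|x-z_i|^2$ is maximal among all indices. The cells of positive area are convex polygons that tile $U$.

**Lemma 2.1 (Euler's formula; [5, Lemma 4]).** *If a convex polygon with at most six sides is tiled by convex polygons with $n_i$ sides, then $\sum_i(n_i-6)\le0$.*

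**Lemma 2.2 (Moment lemma for discs; [7, 11]).** *Let $P$ be a convex $n$-gon, and let $R$ be a regular $n$-gon of the same area centred at the origin. Then $|P\cap B(z,\rho)|\le|R\cap B(0,\rho)|$ for all $z\in\mathbb R^2$ and $\rho>0$.*

### 2.3. Partitions

Consider a finite partition of a bounded set $U\subset\mathbb R^d$ into cells $C_i$ of volume $m_i>0$, each with a point $z_i\in\mathbb R^d$. Put
$$D_p=\frac1{|U|}\sum_i\int_{C_i}|x-z_i|^pdx,\qquad v_\alpha=\Big(\frac1{|U|}\sum_i m_i^\alpha\Big)^{\frac1{\alpha-1}},\qquad v_1=\exp\Big(\frac1{|U|}\sum_i m_i\log m_i\Big).$$
The number $v_\alpha$ is the power mean of order $\alpha-1$, over $x\in U$, of the volume of the cell containing $x$. So it is non-decreasing in $\alpha$, and it increases when cells are merged. If $|U|=1$, then $v_\alpha=1/N_\alpha$.

The ratio $D_p/v_\alpha^{p/d}$ is invariant under dilations. Projecting the points onto the cube and merging cells with the same point gives
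$$C_{p,d}(\alpha)=\inf\{D_p/v_\alpha^{p/d}:\ \text{partitions of cubes}\}.\tag{2.1}$$
In particular $C_{p,d}$ is non-increasing in $\alpha$.

Periodic partitions of $\mathbb R^d$, with finitely many bounded cells per period, are also competitors in (2.1). Indeed, restrict such a partition to a large cube and attach each incomplete cell to a nearest complete one. This affects a vanishing fraction of the cells, and keeps diameters bounded and volumes bounded below. The hexagonal tiling therefore gives
$$C_{p,2}(\alpha)\le c_6(p)\quad\text{for all }\alpha.\tag{2.2}$$

## 3. The quadratic cost: Proof of Theorem 1.1

Put $K=\frac5{12}A=\frac{5\sqrt3}8$. We will deduce the lower bound from the following inequality.

**Proposition 3.1 (Dual inequality).** *Let $U$ be a convex polygon with at most six sides. For any finitely many $z_i\in\mathbb R^2$ and $w_i\ge0$,*
$$\int_U\max_i\,(w_i-|x-z_i|^2)_+\,dx\le\frac{|U|}6+K\sum_iw_i^{12/5}.$$

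### 3.1. The cell inequality

We first bound the contribution of one edge.

**Lemma 3.2 (Edge estimate).** *Let $0<\sigma<b$ and $s=b+\sigma$. For every $\ell>0$,*
$$\int_{-\pi/2}^{\pi/2}\big(\sigma^2-(\ell^2\sec^2t-b)^2\big)_+dt\le M(b,\sigma),$$
*where*
$$M(b,\sigma):=\int_0^{\pi/2}\Big(8\sigma s\sin^2t-\frac{16}3s^2\sin^4t\Big)_+dt=12\sigma^2\int_0^1\frac{v^2(1-v^2)}{\sqrt{2s/(3\sigma)-v^2}}\,dv.\tag{3.1}$$

*Proof.* The two expressions in (3.1) are related by the substitution $\sin t=v\sqrt{3\sigma/(2s)}$.

Write $y=\ell^2\sec^2t$. If $\ell^2\le b-\sigma$, the integral to be bounded equals
$$\int_{b-\sigma}^{b+\sigma}\big(\sigma^2-(y-b)^2\big)\frac{\ell\,dy}{y\sqrt{y-\ell^2}},$$
which increases with $\ell$. If $\ell^2\ge s$, it vanishes. So we may assume that $\ell^2=s\cos^2\varphi\ge b-\sigma$ with $\varphi\in(0,\pi/2)$.

The integrand is then $2\sigma(s-y)-(s-y)^2$ for $|t|\le\varphi$, and zero elsewhere. Direct integration gives
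$$\int_0^\varphi(s-y)\,dt=s(\varphi-\sin\varphi\cos\varphi)=2s\int_0^\varphi\sin^2t\,dt,$$
$$\int_0^\varphi(s-y)^2dt=s^2\Big(\varphi-\sin\varphi\cos\varphi-\frac23\sin^3\varphi\cos\varphi\Big)=\frac83s^2\int_0^\varphi\sin^4t\,dt.$$
Hence the integral equals $\int_0^\varphi(8\sigma s\sin^2t-\frac{16}3s^2\sin^4t)\,dt\le M(b,\sigma)$. ∎

Call a weight $w$ *light* if $w\le1/6$ and *heavy* otherwise. Call it *regular* if $2/3\le w\le4/3$. For heavy $w$ and $u\in\mathbb R$, define
$$\psi_w(u)=\begin{cases}u&\text{if $w$ is regular and }u\ge0,\\ \max\{u,1/6\}&\text{otherwise.}\end{cases}$$

**Lemma 3.3 (Cell inequality).** *Let $\kappa=0.0048$. If $w$ is heavy and $P$ is a convex $n$-gon with the origin in its interior, then*
$$\Phi:=\int_P\Big(\psi_w(w-|x|^2)-\frac16\Big)dx-Kw^{12/5}\le\kappa(n-6).$$

*Proof.* Put $b=w-1/6$. Since $\psi_w(u)-\frac16\le(u-\frac16)_+$, we always have
$$\Phi\le\Delta(w):=\frac\pi2b^2-Kw^{12/5}.\tag{3.2}$$

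*Step 1: Weights that are not regular.* The function $\Delta'(w)=\pi b-Aw^{7/5}$ is concave, and
$$\Delta'(1/6)<0,\qquad\Delta'(2/3)>0.09,\qquad\Delta'(4/3)<-0.2.$$
So the maximum of $\Delta$ on $[1/6,2/3]\cup[4/3,\infty)$ is attained at one of these three points. There
$$\Delta(1/6)<-0.0146,\qquad\Delta(2/3)<-0.016,\qquad\Delta(4/3)<-0.021.$$
Thus $\Phi\le-3\kappa\le\kappa(n-6)$.

From now on $w$ is regular, and $\zeta=w-1\in[-1/3,1/3]$.

*Step 2: The case $n\ge8$.* We have
$$\Delta(1)=\frac{25\pi}{72}-K<0.0083,\qquad\Delta'(1)=\frac{5\pi}6-A\in(0.0199,0.02),\qquad\Delta''(1)=\pi-\frac75A<-0.495.$$
Also $|\Delta'''(w)|=\frac{14}{25}Aw^{-3/5}<1.86$ for $w\ge2/3$. By Taylor's theorem,
$$\Delta(w)\le\Delta(1)+\Delta'(1)\zeta-0.14\,\zeta^2.\tag{3.3}$$
Hence $\Phi\le0.0083+0.02^2/0.56<2\kappa$, which settles the case $n\ge8$.

*Step 3: A bound involving the number of sides.* Let $y(\omega)$ be the squared distance from the origin to $\partial P$ in the direction $\omega$. The integrand in $\Phi$ is $b-|x|^2$ for $|x|^2\le w$, and zero elsewhere. In polar coordinates,
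$$\Phi=\Delta(w)-\frac14\int_0^{2\pi}\big(\min\{y,w\}-b\big)^2d\omega.$$
Since $w-b=1/6$, for $0<\sigma\le1/6$ we have
$$\big(\min\{y,w\}-b\big)^2\ge\sigma^2-\big(\sigma^2-(y-b)^2\big)_+.$$
On each edge, $y=\ell^2\sec^2(\omega-\omega_0)$ for some $\ell>0$ and $\omega_0$, with $|\omega-\omega_0|<\pi/2$. Lemma 3.2 therefore yields
$$\Phi\le\Delta(w)-\frac\pi2\sigma^2+\frac n4M(b,\sigma).\tag{3.4}$$

*Step 4: The case $n=7$.* Take $\sigma=b/7\le1/6$, so that $2s/(3\sigma)=16/3$. By convexity in $v^2$, we have $(16/3-v^2)^{-1/2}\le0.4331+0.0474v^2$ on $[0,1]$. Moreover,
$$\int_0^1v^2(1-v^2)\,dv=\frac2{15},\qquad\int_0^1v^4(1-v^2)\,dv=\frac2{35}.$$
So $\frac74M(b,\sigma)\le1.27\sigma^2$, and (3.4) gives $\Phi\le\Delta(w)-0.006\,b^2$. Using $b^2\ge\frac{25}{36}+\frac53\zeta$ and (3.3), we get
$$\Phi\le0.0042+0.01|\zeta|-0.14\zeta^2<0.0044<\kappa.$$

*Step 5: The case $n\le6$.* Take $\sigma=1/6$, so that $s=w$, and put
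$$M_0(w):=M(b,1/6)=\frac13\int_0^1\frac{v^2(1-v^2)}{\sqrt{4w-v^2}}\,dv.$$
For regular $w$,
$$M_0(w)\ge\frac2{45}\Big(\frac{16}3\Big)^{-1/2}=\frac{\sqrt3}{90}>4\kappa,\qquad M_0''(w)\le\frac8{15}\Big(\frac53\Big)^{-5/2}<0.15.\tag{3.5}$$
At $w=1$, the integrand in the first formula of (3.1) is supported in $[0,\pi/6]$. We have
$$\int_0^{\pi/6}\sin^2t\,dt=\frac\pi{12}-\frac{\sqrt3}8,\qquad\int_0^{\pi/6}\sin^4t\,dt=\frac\pi{16}-\frac{7\sqrt3}{64},$$
and hence
$$M_0(1)=\frac{5\sqrt3}{12}-\frac{2\pi}9,\qquad M_0'(1)=\sqrt3-\frac{5\pi}9.$$
Consequently $\Lambda:=\Delta-\frac\pi{72}+\frac32M_0$ satisfies $\Lambda(1)=\Lambda'(1)=0$. By (3.3) and (3.5),
$$\Lambda(w)\le\big(-0.14+\tfrac34\cdot0.15\big)\zeta^2\le0.$$
Now (3.4) and (3.5) give $\Phi\le\Lambda(w)-\frac{6-n}4M_0(w)\le\kappa(n-6)$. ∎

### 3.2. Proof of the dual inequality

*Proof of Proposition 3.1.* Write $u_i(x)=w_i-|x-z_i|^2$ and
$$J=\int_U\max_i(u_i)_+\,dx-K\sum_iw_i^{12/5}.$$
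We must show that $J\le|U|/6$.

*Step 1: Reduction to a maximizer.* Fix the number of indices. Projecting the $z_i$ onto $U$ does not decrease $J$, and $J\to-\infty$ as $\max_iw_i\to\infty$. So we may assume that the configuration maximizes $J$. Discard the indices with $w_i=0$.

The remaining points are distinct, and each convex set
$$C_i=\{x\in U:u_i\ge0,\ u_i\ge u_j\text{ for all }j\}$$
has positive area. Otherwise we could increase $J$ by setting one weight to zero.

Moreover, $z_i$ is the centroid of $C_i$. Otherwise moving it to the centroid would increase $\int_{C_i}u_i$, and hence $J$. In particular $z_i$ lies in the interior of $C_i$. The inequality $u_j(z_j)\ge u_i(z_j)$ then gives
$$|z_i-z_j|^2\ge w_i-w_j\quad\text{for all }i,j.\tag{3.6}$$

*Step 2: The heavy particles.* If all weights are light, then $J\le|U|/6$ trivially. Otherwise, let $P_i$ be the Laguerre cells in $U$ generated by the heavy particles alone, and let $n_i$ be their numbers of sides. Since $C_i\subset P_i$, the point $z_i$ is interior to $P_i$.

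Define $\psi=\psi_{w_i}(u_i)$ on $P_i$. Lemmas 3.3 and 2.1 give
$$\int_U\psi\,dx\le\frac{|U|}6+K\sum_{i\text{ heavy}}w_i^{12/5}.$$
Almost everywhere, $\psi\ge(u_i)_+$ for every heavy $i$. Therefore
$$\max_i(u_i)_+\le\psi+\sum_{j\text{ light}}(u_j-\psi)_+,$$
and it remains to prove that
$$\int_U(u_j-\psi)_+\,dx\le Kw_j^{12/5}\quad\text{for every light }j.\tag{3.7}$$

*Step 3: The light particles.* Since $u_j\le1/6$, the inequality $u_j>\psi$ can hold only at points of a cell $P_i$ with $w_i$ regular and $0\le u_i=\psi<u_j$. If there are no regular weights, we are done. Otherwise put
$$g=\min_{i\text{ regular}}(u_j-u_i),\qquad E=\{0<g\le u_j\}.$$
The left side of (3.7) is at most $\int_Eg$.

Each $u_j-u_i$ is affine with gradient $2(z_j-z_i)$. So $g$ is concave, and by (3.6),
$$|\nabla g|\ge2\sqrt{2/3-1/6}=\sqrt2\quad\text{almost everywhere}.$$
For $0<t<w_j$, the set $E\cap\{g=t\}$ lies in the boundary of the convex set $\{g\ge t\}\cap\overline B(z_j,\sqrt{w_j-t})$. Its length is thus at most $2\pi\sqrt{w_j-t}$. By the coarea formula,
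$$\int_Eg\,dx\le\sqrt2\,\pi\int_0^{w_j}t\sqrt{w_j-t}\,dt=\frac{4\sqrt2\,\pi}{15}w_j^{5/2}\le\frac{4\sqrt2\,\pi}{15}\,6^{-1/10}\,w_j^{12/5}.$$
The last constant is less than $1$, and $K>1$. This proves (3.7). ∎

### 3.3. Proof of Theorem 1.1

*Step 1: The lower bound.* Take any partition of a convex polygon $U$ with at most six sides, and dilate it so that $v_{12/7}=A$. Put $w_i=(m_i/A)^{5/7}$. Then $\sum_im_iw_i=|U|$ and $Kw_i^{12/5}=\frac5{12}m_iw_i$. Proposition 3.1 gives
$$|U|(1-D_2)=\sum_i\int_{C_i}(w_i-|x-z_i|^2)\,dx\le\Big(\frac16+\frac5{12}\Big)|U|.$$
Hence $D_2\ge5/12=c_6v_{12/7}\ge c_6v_\alpha$ for all $\alpha\le12/7$. Together with (2.1) and (2.2), this proves all the assertions for $\alpha\le12/7$.

*Step 2: Sharpness.* Let $\alpha>12/7$, so that $\frac\alpha{\alpha-1}<\frac{12}5$. Tile the plane by copies of $\mathsf H$, and fix $r<1$. From each tile remove the points at distance more than $r$ from its centre. They make up a fraction $\eta=\eta(r)>0$ of the tile. Cut the removed set periodically into cells of diameter at most $\varepsilon$, each with its own point. Then
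$$D_2\le\frac5{12}-r^2\eta+\varepsilon^2,\qquad v_\alpha\ge A(1-\eta)^{\alpha/(\alpha-1)}.$$
Letting $\varepsilon\to0$, we obtain
$$C_{2,2}(\alpha)\le c_6\,\frac{1-\frac{12}5r^2\eta}{(1-\eta)^{\alpha/(\alpha-1)}}=c_6\Big(1-\Big(\frac{12}5-\frac\alpha{\alpha-1}\Big)\eta+o(\eta)\Big)\quad\text{as }r\to1.$$
This is less than $c_6$ for $r$ close to $1$. ∎

## 4. Arbitrary densities: Proof of Theorem 1.2

Extend $f$ by zero outside $\Omega$. Put $\gamma=1/(2-\alpha)$, and write $\delta=\frac{c_6}{1-\alpha}\varepsilon^{2(2-\alpha)}$. The prefactor of $\mathrm{m_p}$ in the theorem is then $\varepsilon^{-2}$.

*Step 1: Upper bounds.* Fix a square grid. In each grid square $S$ on which $f$ has mean $g_S>0$, use the partition induced by a regular hexagonal tiling with cells of area $g_S^{\gamma-1}\varepsilon^2$. Drop the cells of zero mass. Let $I'=\sum_Sg_S^\gamma|S|$.

On $S$, the squared distance to the nearest centre, divided by $\varepsilon^2$, converges weakly$^*$ in $L^\infty$ to $c_6g_S^{\gamma-1}$. The number of cells in $S$ is at most $(1+o(1))|S|g_S^{1-\gamma}\varepsilon^{-2}$. Using the concavity of $m\mapsto m^\alpha$ in each square, we obtain measures with
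$$W_2^2(f,\mu)\le\varepsilon^2(c_6I'+o(1)),\qquad\sum_im_i^\alpha\le\varepsilon^{-2(1-\alpha)}(I'+o(1)).$$
Moving each centre to a nearest point of $\Omega$ preserves these bounds. Indeed, the centre serving $x\in\Omega$ moves by $O(\varepsilon)$, and by $o(\varepsilon)$ if $x$ is a density point of $\Omega$, so dominated convergence applies.

Since $I'\to I$ as the grid is refined, both upper bounds follow.

*Step 2: A local lower bound.* Choose measures $\mu_\varepsilon$ and partitions $(C_i)$ whose penalized energy is within $o(\varepsilon^2)$ of $\mathrm{m_p}$. By Step 1, $\mu_\varepsilon$ converges weakly to $f\,dx$. The energy divided by $\varepsilon^2$ is $\int e_\varepsilon f\,dx$, where
$$e_\varepsilon(x)=\varepsilon^{-2}|x-z_i|^2+\frac{c_6}{1-\alpha}(m_i/\varepsilon^2)^{\alpha-1}\quad\text{on }C_i.$$
Let $S$ be a closed square, and let $g>0$ satisfy
$$\int_S|f-g|\,dx\le\eta g|S|.\tag{4.1}$$
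Set $a=g^{\gamma-1}$, $R^2=a\varepsilon^2/A$ and $t_i=m_i/(ga\varepsilon^2)$. Define
$$w_*=1+\frac5{12(1-\alpha)},\qquad w_i=\min\Big\{1+\frac5{12}\log t_i,\ w_*\Big\},\qquad u=\max_i\Big(w_i-\frac{|x-z_i|^2}{R^2}\Big)_+.$$
Then $0\le u\le w_*$. Since $(ga)^{\alpha-1}=a$ and $\frac{t^{\alpha-1}}{1-\alpha}\ge\big(\frac1{1-\alpha}-\log t\big)_+$, on $C_i$ we have
$$e_\varepsilon=\frac aA\Big(\frac{|x-z_i|^2}{R^2}+\frac5{12}\,\frac{t_i^{\alpha-1}}{1-\alpha}\Big)\ge\frac aA(w_*-u).$$

Apply Proposition 3.1, dilated by $R$, to the particles with $w_i>0$ that lie within distance $R\sqrt{w_*}$ of $S$. The others do not affect $u$ on $S$. For these particles $w_i^{12/5}\le e^{12(w_i-1)/5}\le t_i$, so $KR^2w_i^{12/5}\le\frac5{12}m_i/g$. By weak convergence, their total mass is at most $\int_Sf+o(1)$. Hence
$$\limsup_{\varepsilon\to0}\int_Su\,dx\le\Big(\frac16+\frac5{12}(1+\eta)\Big)|S|.$$
Using (4.1) to replace $f$ by $g$, we conclude that
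$$\liminf_{\varepsilon\to0}\int_Se_\varepsilon f\,dx\ge c_6g^\gamma|S|\Big(\frac{2-\alpha}{1-\alpha}-\Big(1+\frac{12}5w_*\Big)\eta\Big).\tag{4.2}$$

*Step 3: Conclusion.* By the Lebesgue differentiation theorem and Vitali's covering theorem, almost all of $\{f>0\}$ is covered by disjoint squares satisfying (4.1), each with its own $g$. On each of them, Jensen's inequality gives $\int_Sf^\gamma\le(1+\eta)^\gamma g^\gamma|S|$. Summing (4.2) and letting $\eta\to0$ proves the lower bound for $\mathrm{m_p}$.

Finally, given $L$, choose $\varepsilon$ so that $L=I\varepsilon^{-2(1-\alpha)}$. Then
$$\mathrm{m_c}(\alpha,L)\ge\mathrm{m_p}(\alpha,\delta)-\delta L=\varepsilon^2(c_6I+o(1)),$$
which is the lower bound for $\mathrm{m_c}$. ∎

## 5. Other exponents: Proof of Theorem 1.3

### 5.1. The area of a union of discs

For $0\le r\le1$, define $\varphi(r)=0$ if $r\le h$, and $\varphi(r)=\arccos(h/r)$ if $r>h$. Put
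$$\theta(r)=\sqrt3\tan\varphi(r),\qquad k(r)=\frac\pi{3\sqrt3}\sin2\varphi(r)-\varphi(r).$$
Elementary geometry gives
$$|\mathsf H\cap B(0,r)|=\theta(r)A+(\pi-6\varphi(r))r^2.\tag{5.1}$$
Define $e(\rho,r)=7(\rho-r)^2$ for $\rho>r$, and $e(\rho,r)=\min\{7(\rho-r)^2,3r^2\}$ for $0\le\rho\le r$.

**Lemma 5.1 (Unequal discs).** *Let $U$ be a convex polygon with at most six sides, and let $r\in[0,1]$. Then $k(r)\ge0$, and any finitely many discs $B_i=B(z_i,\rho_i)$ satisfy*
$$\Big|U\cap\bigcup_iB_i\Big|\le\theta(r)|U|+\sum_i\Big[(\pi-6\varphi(r))\rho_i^2+k(r)\,e(\rho_i,r)\Big].$$

*Proof.* For $r\le h$ this is subadditivity of area. Let $r>h$, and drop $r$ from the notation for $\varphi,\theta,k$. Note that $0<\theta\le1$.

*Step 1: One polygon.* Let $g(\omega)=\arctan(\theta\tan\omega)$ and $\Psi_n=\pi-ng(\pi/n)$. We claim that every convex $n$-gon $P$ and every disc $B$ of radius $\rho$ satisfy
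$$|P\cap B|-\theta|P|\le\rho^2\Psi_n.\tag{5.2}$$
By Lemma 2.2 we may take $P$ regular and concentric with $B$. The left side is non-decreasing in $|P|$ while $P\subset B$, and decreasing once $B\subset P$. So we may assume that the inradius of $P$ is $\rho\cos t$ with $0\le t\le\pi/n$. The left side is then
$$\rho^2\Big(\pi-nt+n\sin t\cos t-\theta n\cos^2t\tan\frac\pi n\Big).$$
This is maximal at $t=g(\pi/n)$, where it equals $\rho^2\Psi_n$.

*Step 2: Dependence on $n$.* We have $\Psi_6=\pi-6\varphi$ and $\partial_n\Psi_n|_{n=6}=k$. The derivative
$$g'(\omega)=\frac\theta{1-(1-\theta^2)\sin^2\omega}$$
is non-decreasing on $[0,\pi/2)$ and convex on $[0,\pi/4]$. The first property shows that $k\ge0$ and that $\Psi_n$ is concave in $n\ge3$. Since $\Psi_n=\pi-\pi\int_0^1g'(\pi v/n)\,dv$, the second shows that $\Psi_n$ is concave in $1/n$ for $n\ge4$. Therefore
$$\Psi_n-\Psi_6\le6k(1-6/n)\quad(n\ge4),\qquad\partial_n\Psi_n|_{n=4}\ge\tfrac94k,\qquad\Psi_3-\Psi_6\le-\tfrac{21}4k.$$

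Let $X_n=\rho^2(\Psi_n-\Psi_6)-kr^2(n-6)$. For $n\ge4$,
$$X_n\le k\big(6\rho^2+6r^2-36\rho^2/n-nr^2\big)\le6k(\rho-r)^2.$$
For $n=3$,
$$X_3\le k\big(3r^2-\tfrac{21}4\rho^2\big)=k\Big(7(\rho-r)^2-\big(\tfrac72\rho-2r\big)^2\Big).$$
If $\rho\le r$, concavity in $n$ also gives $X_n\le k(n-6)(\rho^2-r^2)\le3kr^2$. In all cases,
$$\rho^2\Psi_n\le\rho^2\Psi_6+k\,e(\rho,r)+kr^2(n-6).\tag{5.3}$$

*Step 3: Summation.* We may assume that the centres are distinct. Let $P_i$ be the Laguerre cells in $U$ with weights $\rho_i^2$. A point of $P_i$ that lies in some disc lies in $B_i$. Sum (5.2) and (5.3) over the cells of positive area and apply Lemma 2.1. The remaining discs contribute non-negative terms to the claimed bound. ∎

### 5.2. The dual inequality

Let $\tau=c_6(p)A^{p/2}$ be the mean of $|x|^p$ over $\mathsf H$, and let $\lambda=p\tau/2$.

**Proposition 5.2.** *Let $1\le p\le4$, and let $U$ be a convex polygon with at most six sides. For any finitely many $z_i\in\mathbb R^2$ and $w_i\in\mathbb R$,*
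$$\int_U\max_i\,(w_i-|x-z_i|^p)_+\,dx\le(1-\tau-\lambda)|U|+A\lambda\sum_i\exp\Big(\frac{w_i-1}\lambda\Big).$$

*Proof.* We may assume that all $w_i>0$.

*Step 1: Slicing.* The left side equals
$$\int_0^\infty\Big|U\cap\bigcup_{w_i>t}B\big(z_i,(w_i-t)^{1/p}\big)\Big|\,dt.$$
At level $t$, apply Lemma 5.1 with $r=r(t)=(1-t)_+^{1/p}$. This gives the upper bound
$$|U|\int_0^1\theta(r(t))\,dt+\sum_i\big[G(w_i-1)+E(w_i-1)\big],$$
where, with $\rho=(1+\zeta-t)^{1/p}$,
$$G(\zeta)=\int_0^{1+\zeta}(\pi-6\varphi(r))\rho^2\,dt,\qquad E(\zeta)=\int_0^{1+\zeta}k(r)\,e(\rho,r)\,dt.$$

Put $q=1+2/p$ and $s(\omega)=h\sec\omega$. The quantity $\pi-6\varphi(r)$ is six times the measure of $\{\omega\in[0,\pi/6]:s(\omega)>r\}$. By Fubini's theorem,
$$G(\zeta)=\frac6q\int_0^{\pi/6}(s^p+\zeta)_+^q\,d\omega.$$
Integration over $\mathsf H$ in polar coordinates shows that $G(0)=A\lambda$ and $G'(0)=A$. Integrating (5.1) in $t$ then gives $\int_0^1\theta(r(t))\,dt=1-\tau-\lambda$.

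It remains to prove that
$$E(\zeta)\le S(\zeta):=A\lambda e^{\zeta/\lambda}-G(\zeta)\quad\text{for }\zeta>-1.\tag{5.4}$$

*Step 2: The error term.* The substitution $r=h\sec\varphi$ gives
$$\bar k:=\int_h^1k(r)\,dr=\frac\pi6(\log3-2)+\frac{\sqrt3}4\log3<0.00375.$$
We have $|\rho-r|\le|\zeta|r^{1-p}$, $|dt|=pr^{p-1}|dr|$ and $7h^{1-p}<12$. Hence
$$E(\zeta)\le12p\bar k\,\zeta^2\quad\text{for all }\zeta>-1,\qquad E(\zeta)\le3p\bar k\quad\text{for }\zeta\le0.\tag{5.5}$$

*Step 3: The case $\zeta\ge0$.* Since $\tau\le2/(p+2)$, we have $\lambda\le1/q<1$. So the second derivative of $A\lambda e^{\zeta/\lambda}$ is at least $A(p+2)e^\zeta/p$. On the other hand,
$$G''(\zeta)=\frac{12}p\int_0^{\pi/6}(s^p+\zeta)^{q-2}d\omega\le\begin{cases}2\pi e^\zeta/p&\text{if }1\le p\le2,\\ 8\pi/(3p)&\text{if }2\le p\le4.\end{cases}$$
Both $3A-2\pi$ and $4A-8\pi/3$ exceed $3/2$, so $S''\ge3/8$. Since $S(0)=S'(0)=0$, we get $S(\zeta)\ge\frac3{16}\zeta^2\ge0.18\,\zeta^2\ge E(\zeta)$.

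*Step 4: The case $\zeta=-v$ with $0<v<1$.* Give $[0,\pi/6]$ the probability measure with density proportional to $s^{p+2}$, and let $\xi=s^{-p}\in[1,h^{-p}]$. Then
$$G(-v)=A\lambda\,\mathbb E(1-v\xi)_+^q,\qquad q\,\mathbb E\xi=G'(0)/G(0)=1/\lambda.$$
We have $(1-v\xi)_+e^{v\xi}\le(1-v)e^v\le(1-v^2)^{1/2}$. Hoeffding's lemma [12] gives
$$\mathbb Ee^{-qv\xi}\le e^{-v/\lambda+\eta v^2}\le e^{-v/\lambda}(1-v^2)^{-\eta},\qquad\eta:=\tfrac18q^2(h^{-p}-1)^2.$$
If $0<\gamma\le\min\{1,q/2-\eta\}$ and $0<\lambda_0\le\lambda$, it follows that
$$S(-v)\ge A\lambda e^{-v/\lambda}\big(1-(1-v^2)^\gamma\big)\ge F(v):=\gamma A\lambda_0\,v^2e^{-v/\lambda_0}.$$

We now choose $\gamma$ and $\lambda_0$. The number $\eta$ increases with $p$, because $q(h^{-p}-1)=(p+2)\frac{h^{-p}-1}p$. With all integrals over $[0,\pi/6]$, Jensen's inequality gives
$$\lambda=\frac1q\,\frac{\int s^{p+2}}{\int s^2}\ge\frac1q\Big(\frac{\int s^3}{\int s^2}\Big)^p=\frac p{p+2}\Big(\frac12+\frac38\log3\Big)^p\ge\frac p{p+2}\,0.911^p.$$
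The last expression is log-concave in $p$, so on any interval its minimum is at an endpoint. We obtain the following admissible values and bounds.

| $p$ | $\eta\le$ | $\gamma$ | $\lambda_0$ | $F(1/2)>$ | $F(1)>$ | $3p\bar k<$ |
|---|---|---|---|---|---|---|
| $[1,2]$ | $1/18$ | $17/18$ | $0.3$ | $0.034$ | $0.026$ | $0.0225$ |
| $[2,4]$ | $49/288$ | $167/288$ | $0.414$ | $0.046$ | $0.055$ | $0.045$ |

The function $F$ is log-concave, so $F\ge3p\bar k$ on $[1/2,1]$. Since $F(v)/v^2$ is decreasing, $F(v)\ge12p\bar kv^2$ on $(0,1/2]$. By (5.5), this proves (5.4). ∎

*Proof of Theorem 1.3.* Take a partition of a square $U$, and dilate it so that $v_1=A$. Put $w_i=1+\lambda\log(m_i/A)$. Then $\sum_im_iw_i=|U|$, and Proposition 5.2 gives
$$|U|(1-D_p)\le(1-\tau-\lambda)|U|+\lambda|U|.$$
Thus $D_p\ge\tau=c_6(p)v_1^{p/2}\ge c_6(p)v_\alpha^{p/2}$ for all $\alpha\le1$. Now use (2.1) and (2.2). ∎

## 6. Large exponents: Proof of Theorem 1.4

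By monotonicity in $\alpha$ we may assume that $0<\alpha<1$. Let $V_d$ be the volume of the unit ball. Let $\vartheta$ be the infimum of the number of balls per unit volume over all coverings of $\mathbb R^d$ by unit balls.

Covering a cube $U$ requires at least $\vartheta|U|$ unit balls, and $(\vartheta+o(1))|U|$ balls suffice as $|U|\to\infty$. For $d\ge2$, the covering density $\vartheta V_d$ is strictly greater than $1$, by the bound of Coxeter, Few and Rogers [6].

*Step 1: A lower bound for $\alpha=0$.* We show that
$$\liminf_{p\to\infty}C_{p,d}(0)^{d/p}\ge\vartheta.\tag{6.1}$$
Take a partition of a cube $U$ into $N$ cells, and let $Z$ be its set of points. After dilating and repeating it, we may assume that $D_p=1$ and that $U$ has side at least $1$. Then $(D_p/v_0^{p/d})^{d/p}=N/|U|$.

Fix $\eta\in(0,1/2)$. Let $Y$ be a maximal $2\eta$-separated subset of $\{x\in U:\operatorname{dist}(x,Z)>1+2\eta\}$. The sets $U\cap B(y,\eta)$, $y\in Y$, are disjoint, and each has volume at least $V_d(\eta/2)^d$. They lie in $\{x\in U:\operatorname{dist}(x,Z)>1+\eta\}$, which has volume at most $(1+\eta)^{-p}|U|$ by Markov's inequality.

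The closed balls of radius $1+2\eta$ centred at the points of $Z\cup Y$ cover $U$. Therefore
$$\frac N{|U|}\ge\frac\vartheta{(1+2\eta)^d}-\frac{(1+\eta)^{-p}}{V_d(\eta/2)^d}.$$
This bound does not depend on the partition. Letting $p\to\infty$ and then $\eta\to0$ proves (6.1).

*Step 2: An upper bound for $\alpha>0$.* Cover a large cube $U$ by $(\vartheta+o(1))|U|$ unit balls. Among the balls contained in $U$, select a maximal family with disjoint interiors. Every point of $U$ at distance at least $2$ from $\partial U$ lies within distance $3$ of a selected centre. So at least $(3^{-d}V_d^{-1}-o(1))|U|$ balls are selected.

Make each selected ball a cell. Assign every other point of $U$ to one of the remaining balls that contains it, and use the centres as the points $z_i$. Then $D_p\le1$ for every $p$.

By concavity,
$$m^\alpha\le(1-\alpha)\vartheta^{-\alpha}+\alpha\vartheta^{1-\alpha}m\quad\text{for all }m\ge0,$$
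with equality only at $m=1/\vartheta$. Since $V_d\ne1/\vartheta$, the two sides differ at $m=V_d$ by some $\beta=\beta(\alpha,d)>0$. Summing over the cells gives
$$v_\alpha^{\alpha-1}=\frac1{|U|}\sum_im_i^\alpha\le\vartheta^{1-\alpha}-\frac\beta{3^dV_d}+o(1).$$
By (2.1), for every $p\ge1$,
$$C_{p,d}(\alpha)^{d/p}\le\Big(\vartheta^{1-\alpha}-\frac\beta{3^dV_d}\Big)^{\frac1{1-\alpha}}<\vartheta.$$
The middle term does not depend on $p$. Comparison with (6.1) completes the proof. ∎
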